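\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\M}{\mathsf M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
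\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{Quasiconformal rigidity of stratified Lie groups\\ and the geometry of $\alpha$-modulation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Xie's conjecture: on a stratified Lie group of any step that is neither abelian nor a Heisenberg group, every quasiconformal homeomorphism is bi-Lipschitz. We use this to classify the generalized $\alpha$-coverings $\cQ^\alpha(G)$, $0\le\alpha<1$, up to quasi-isometry. The covering always determines $G$, and it determines $\alpha$ precisely when $G$ is neither abelian nor a Heisenberg group. In step at most two we show that quasi-isometries lift to the function spaces, which classifies the spaces $M^{s,\alpha}_{p,q}(G)$ with given $p,q$ up to geometric isomorphism.
\end{abstract}

\section{Introduction}

An admissible covering carries a metric, obtained by counting the sets in a shortest chain between two points. Its large scale geometry has become a tool for comparing decomposition spaces \cite{BL,FK}. Berge \cite{B} attached coverings $\cQ^\alpha(G)$ to every stratified Lie group $G$, with sets of diameter about $(1+|x|)^\alpha$ near $x$. In step at most two these give the $\alpha$-modulation spaces $M^{s,\alpha}_{p,q}(G)$. He asked when there is a \textit{geometric embedding} between two such spaces, that is, a linear embedding that moves frequencies along a quasi-isometric embedding, and obtained partial answers for $\alpha=0$. The problem leads to three questions.
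\begin{enumerate}[label=\arabic*)]
\item Does every quasi-isometry of coverings come from an isomorphism of the function spaces?
\item Does the large scale geometry of $\cQ^\alpha(G)$ determine $G$ and $\alpha$?
\item Which stratified Lie groups have quasiconformal homeomorphisms that are not bi-Lipschitz?
\end{enumerate}
The third question enters because a quasi-isometry that changes $\alpha$ looks, from far away, like a quasiconformal map $f$ with $|f(x)|\asymp|x|^\kappa$ and $\kappa\neq1$. Such maps exist on $\R^n$ and on the Heisenberg groups $\mathbb H_n$. Xie's \textit{quasisymmetric rigidity conjecture}, see \cite{KMX1,KMX2}, predicts that these groups are the complete answer to 3). Our main result confirms this.

\begin{theorem*}[Main Theorem]
Let $G$ be a stratified Lie group that is not isomorphic to $\R^n$ or $\mathbb H_n$ for any $n$. Then every quasiconformal homeomorphism $G\to G$ is bi-Lipschitz.
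\end{theorem*}

The first cases are due to Pansu \cite{P} and include the quaternionic Heisenberg groups. Smooth quasiconformal homeomorphisms of groups that are \textit{rigid} in the sense of Ottazzi and Warhurst \cite{OW} are affine \cite{CO}, and $1$-quasiconformal maps are smooth \cite{CC}. Following work of Xie \cite{X1,X2}, Le Donne and Xie \cite{LX} proved the conjecture when the automorphism group acts reducibly on the first layer. Kleiner, M\"uller and Xie \cite{KMX1,KMX2} proved it for nonrigid groups. We use these last two theorems and settle the remaining case of rigid groups with irreducible first layer.

In that case there is no invariant foliation, and the differential of the map is merely a measurable function with values in a possibly noncompact and disconnected group. We rule out its oscillation with a Caccioppoli inequality. Each noncompact simple factor of the automorphism group is controlled in one of two ways. Either we find a class in $H^*(\g)$ with nonnegative matrix coefficient, or we show that the signed images of certain cosets split into regular sheets. The main theorem has the following consequence.

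\begin{theorem*}
Let $G,H$ be stratified Lie groups and $0\le\alpha_1,\alpha_2<1$. The coverings $\cQ^{\alpha_1}(G)$ and $\cQ^{\alpha_2}(H)$ are quasi-isometric if and only if $G\simeq H$ and either $\alpha_1=\alpha_2$ or $G$ is abelian or a Heisenberg group. In step at most two, the same condition decides whether $M^{s_1,\alpha_1}_{p,q}(G)$ and $M^{s_2,\alpha_2}_{p,q}(H)$ are geometrically isomorphic.
\end{theorem*}

Section \ref{s2} collects the analytic tools. In Section \ref{s3} we reduce the group in which the differentials lie, and in Section \ref{s4} we develop the Caccioppoli inequalities. The main theorem is proved in Section \ref{s5} and applied to $\alpha$-modulation spaces in Section \ref{s6}. Section \ref{s7} returns to the three questions.

\section{Preliminaries}\label{s2}

The letters $c,C$ denote positive constants that may change from line to line, and $\avg_B$ is the mean over $B$. Inner products are extended bilinearly to complexifications. We use the structure theory of real reductive groups as presented in \cite{Kn}.

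\subsection{Stratified Lie Groups and Quasisymmetric Maps}

We identify $G$ with its Lie algebra $\g=V_1\oplus\dots\oplus V_s$ through the exponential map and write $x_j$ for the components of $x$. Let $n=\dim G$, let $Q$ be the homogeneous dimension, and let $\delta_t=t^{\mathsf D}$ be the dilations, where $\mathsf D=j$ on $V_j$. We fix a Carnot--Carath\'eodory distance $d$ and put $|x|=d(0,x)$ and $B_r=B(0,r)$. The real algebraic group of automorphisms preserving the layers is denoted by $\Aut(G)$. An \textit{affine} map is an element of $\Aut(G)$ followed by a left translation.

A homeomorphism $f:G\to G$ is \textit{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if
\[
d(fx,fy)\le\eta\big(d(x,y)/d(x,z)\big)\,d(fx,fz),\qquad x\ne z.
\]
For $n\ge2$ the quasisymmetric and the quasiconformal homeomorphisms of $G$ coincide \cite{HK1}. The following facts are standard \cite{P,HK2}. The Pansu differential $Df\in\Aut(G)$ exists almost everywhere and $|Df|_{V_1}|^Q\le C_\eta|\det Df|$. The function $|\det Df|$ is the Jacobian in the change of variables formula, and $\det Df$ has constant sign, namely the degree of $f$. The map is horizontally $W^{1,Q}_{\rm loc}$ with $f^{-1}Xf=Df\,X$ for $X\in V_1$. Normalized families of $\eta$-quasisymmetric maps are equicontinuous.

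The group is \textit{rigid} if its smooth contact vector fields on a connected open set form a finite-dimensional space. Abelian and Heisenberg groups are not rigid.

\begin{theorem}\label{known}
A quasisymmetric map $f:G\to G$ is bi-Lipschitz in each of the following cases.
\begin{enumerate}[(a)]
\item There is a subspace $0\ne U\subsetneq V_1$ with $Df\,U=U$ almost everywhere \cite[Theorem 1.1 and Section 4.1]{LX}.
\item The group is nonrigid and is neither abelian nor a Heisenberg group \cite{KMX1,KMX2}.
\end{enumerate}
\end{theorem}

\subsection{Pullback of Forms}

We regard differential forms as functions with values in $\Lambda\g^*$ and give $V_j^*$ \textit{weight} $j$. Then $d=d_0+d_1+\cdots$, where $d_j$ raises the weight by $j$. Here $d_0$ is the Lie algebra differential and $d_1=\sum X_i^*\wedge X_i$, summed over a basis of $V_1$. For quasisymmetric $f$ we write $f^*a=(Df)^*(a\circ f)$.

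We use the center of mass mollification of \cite{KMX1}, but with a signed kernel. Fix $\chi\in C_c^\infty(B_1)$ with $\int\chi P=P(0)$ for all polynomials $P$ up to a large degree depending only on $G$. Let $f_r(x)$ be the solution $b$ of
\[
\int\log\big(b^{-1}f(x\,\delta_ry)\big)\chi(y)\,dy=0 .
\]
Solving layer by layer shows that $b$ is unique and is a polynomial in finitely many moments $\int P(f(x\,\delta_ry))\chi(y)\,dy$. Hence $f_r(x)$ is smooth in $(x,r)$. The construction commutes with affine maps of the target and fixes affine maps. By $f_r^*$ we mean the ordinary pullback. The next lemma is a version of the pullback theorem of \cite{KMX1}.

\begin{lemma}\label{pull}
Let $f$ be quasisymmetric. If $\omega\in\Lambda\g^*$ has weight $w$, the part of $f_r^*\omega$ of weight at most $w$ tends to $f^*\omega$ in $L^1_{\rm loc}$ as $r\to0$. If $a,c$ are smooth forms of pure degree and weight with $d_0a=d_0c=0$, the degrees add up to $n-1$, the weights add up to $Q-1$, and $c$ has compact support, then
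\begin{equation}\label{stokes}
\int f^*(d_1a)\wedge c+(-1)^{\deg a}f^*a\wedge d_1c=0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi(y)=\delta_{1/r}\big(f(x)^{-1}f(x\,\delta_ry)\big)$. The component of weight $w'$ of $f_r^*\omega(x)$ is $r^{w-w'}$ times the corresponding component at $0$ for the mollification of $\psi$ at scale one. The latter is at most $C(\operatorname{diam}\psi(B_1))^w\le C(\avg_{B(x,r)}|\det Df|)^{w/Q}$. For almost every $x$ we have $\psi\to Df(x)$ locally uniformly. Uniform integrability gives the first claim, and \eqref{stokes} is the limit of $\int d(f_r^*a\wedge c)=0$.
\end{proof}

\subsection{Systems of Finite Type}

Let $\cL$ be a matrix of left-invariant differential operators that is homogeneous once degrees are assigned to its rows and columns. We say that $\cL$ has \textit{finite type} if $\cL u=0$ has no solution $u=e^{\xi(x_1)}u_0$ with $0\ne\xi\in V_1^*\otimes\C$ and $u_0\ne0$. For contact fields, the finiteness statement below is the criterion of \cite{DR,OW}.

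\begin{lemma}\label{finite}
If $\cL$ has finite type, all distributional solutions on a connected open set are polynomials of bounded degree. If a test function $k$ supported in an open box annihilates all solutions, then $k=\cL^*k'$ for a test function $k'$ supported in the same box.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the graded $U(\g_\C)$-module presented by $\cL$. By hypothesis, $\mathcal M/[\g,\g]\mathcal M$ is supported at $\xi=0$ and is therefore finite-dimensional. We claim that $\dim\mathcal M<\infty$. By induction on the step we may assume that $s\ge2$ and $\dim\mathcal M/V_s\mathcal M<\infty$. Then $\mathcal M$ is finitely generated over the symmetric algebra of $V_s$. Its fibre at $\mu\in V_s^*\otimes\C$ is a finite-dimensional representation in which $V_s\subset[\g,\g]$ acts by the scalars $\mu$. Taking traces shows that the fibre vanishes for $\mu\ne0$, which proves the claim.

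Hence every left-invariant derivative of $u$ of high homogeneous degree is a differential operator applied to $\cL u$. By homogeneity the same holds for all Euclidean derivatives of some order $N$. This gives the first statement. For the second, finite-dimensional duality gives a test function $k_0$ such that $k-\cL^*k_0$ annihilates the polynomials of degree less than $N$. Such a function is a sum of $N$-th derivatives of test functions in the box.
\end{proof}

Write a quasisymmetric map as $\phi(x)=x\exp u(x)$ and call $u$ its \textit{displacement}. With $b=(D\phi-I)|_{V_1}$, differentiation gives
\[
Xu+[X,u]=\frac{\ad u}{1-e^{-\ad u}}\,bX,\qquad X\in V_1 .
\]
From now on $\cL u$ denotes the components of the left side in $V_2\oplus\dots\oplus V_s$. Its kernel consists of the contact fields. The dilates of an exponential solution span an infinite-dimensional space, so $\cL$ has finite type if $G$ is rigid. In particular, a step two group is nonrigid if some nonzero $Y\in V_1$ has $\operatorname{rank}\ad Y\le1$.

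If $u$ is bounded on a ball, then
\begin{equation}\label{quad}
|\cL u|\le C|u||b| .
\end{equation}
Composing $\phi$ with a left translation, chosen layer by layer, we can give $u$ mean zero on the ball. Then $u$ is bounded in terms of the diameters of the ball and its image. The Poincar\'e inequality \cite{HaK}, applied to $u_1,u_2,\dots$ in turn, yields
\begin{equation}\label{poinc}
\|u\|_{L^2}+\textstyle\sum_i\|X_iu\|_{L^2}\le C\|b\|_{L^2}.
\end{equation}

\section{The Structure Group}\label{s3}

By Theorem \ref{known}(b), it suffices to refute the following standing assumption of Sections \ref{s3}--\ref{s5}:
\begin{equation}\label{H}
\text{$G$ is rigid and has a quasisymmetric map that is not bi-Lipschitz.}\tag{H}
\end{equation}

\subsection{Definition and Roots}

Choose an open subgroup $\Gamma\subset\Aut(G)$ that is minimal with the property that the differential of every quasisymmetric map lies almost everywhere in a single coset $A\Gamma$. This is possible since $\Aut(G)$ has finitely many components. The function $J(A)=\det A$ is positive on $\Gamma$. After composing with automorphisms, we need only consider maps with $Df\in\Gamma$.

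By Theorem \ref{known}(a) and \eqref{H}, the group $\Gamma$ is irreducible on $V_1$. Thus $\Aut(G)$ is reductive, and by \cite{Mo} there is an inner product on $\g$ for which it is closed under transposition. The layers are then orthogonal. Let $K$ be the orthogonal part of $\Gamma$ and $\fp$ the space of symmetric graded derivations with trace zero on $V_1$. By irreducibility, no nonzero element of $\fp$ commutes with $\Gamma$, so $\fp$ also has trace zero on $\g$. Each $A\in\Gamma$ is uniquely
\[
A=\delta_t\hat A,\qquad t=J^{1/Q},\qquad \hat A=k\,e^{p(A)},\quad k\in K,\ p(A)\in\fp .
\]
Let $\fl=\fp+[\fp,\fp]$, with connected group $L$. Fix a maximal abelian subspace $\fa\subset\fp$ and positive restricted roots. We denote the root spaces by $\fl_\gamma$ and the sums of the positive and negative ones by $\fu^\pm$. Let $\M\subset K$ be the subgroup preserving $\fa$ and the set of positive roots. Then $\Gamma=L\,\M\,\{\delta_t\}$. Note that $\M$ may act nontrivially on $\fa$. Highest weights are restricted weights unless we say otherwise.

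We identify forms with multivectors, so that $A^*=A^T$. The space of \textit{harmonic} forms $\ker d_0\cap\ker d_0^T\subset\Lambda\g$ is $\Gamma$-invariant and represents both $H^*(\g)$ and $H_*(\g)$. If a graded subspace $\fb$ and its complement $\fb^\perp$ are subalgebras, then the volume element of $\fb$ is harmonic, since it and its Hodge dual are cycles.

\subsection{Decoupling}

The next lemma abstracts the constancy of the permutation of factors in the product rigidity theorem of \cite{KMX1}.

\begin{lemma}\label{dec}
Let $\Gamma_1\subset\Gamma$ be an open subgroup. Let $S,T$ be $\Gamma_1$-invariant spaces of harmonic forms of degrees $k,k+1$ and weights $w,w+1$. Suppose that $V_1\wedge S\not\perp T$, while $V_1\wedge AS\perp T$ for all $A\in\Gamma\setminus\Gamma_1$. Then $\Gamma_1=\Gamma$.
\end{lemma}

\begin{proof}
Let $Df\in\Gamma$ and $A\in K$, and let $\mathbf 1_A$ be the indicator of $\{(Df)^{-1}\in A\Gamma_1\}=\{(Df)^T\in A\Gamma_1\}$. Take test forms $a,c$ with values in $S$ and $*T$, and put $a'=\mathbf 1_Af^*a$ and $c'=\mathbf 1_Af^*c$. These have values in $AS$ and $*AT$.

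Apply \eqref{stokes} to $a$ and a test form with values in $*AT$. By orthogonality, both integrands vanish where $\mathbf 1_A=0$. Thus the distribution $d_1a'$ has the same component in $AT$ as $\mathbf 1_Af^*d_1a$. Likewise $d_1c'$ has the same component in $*AS$ as $\mathbf 1_Af^*d_1c$. The pullback of a test form of weight $j$ lies in $L^{Q/j}$, so the relevant exponents are conjugate. We may therefore convolve $c'$ on the left, integrate by parts, and pass to the limit:
\[
\int\mathbf 1_A\,f^*\big(d_1(a\wedge c)\big)=0 .
\]
The products $a_0\wedge c_0$ with $a_0\in S$, $c_0\in *T$ span the forms $i_X\mathrm{vol}$ with $X$ in a nonzero $\Gamma_1$-invariant subspace $U\subset V_1$. Changing variables gives $X(\mathbf 1_A\circ f^{-1})=0$ for $X\in U$. Hence, for $g=f^{-1}$, the coset $Dg\,\Gamma_1$ is constant on almost every left coset of the subgroup $G_U$ generated by $U$.

If $U=V_1$, the minimality of $\Gamma$ gives $\Gamma_1=\Gamma$. Suppose $U\ne V_1$. Integration along horizontal lines shows that $g$ maps almost every coset of $G_U$ into a coset of one of the finitely many groups $G_{AU}$. For each of these groups, the cosets with this property form a closed set. The closed sets cover $G/G_U$ and are disjoint by invariance of domain, so only one is nonempty. Thus $Dg\,U$ is constant and $g$ is bi-Lipschitz by Theorem \ref{known}(a). As $f$ was arbitrary, this contradicts \eqref{H}.
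\end{proof}

Call $\mu/j\in\fa^*$ a \textit{derived point} if $j\geq2$ and $\mu$ is an $\fa$-weight of $V_j$.

\begin{lemma}\label{points}
Let $h\in\fa$ be dominant and let $\mu$ be an $\fa$-weight of $V_1$. The set of derived points $q$ with $q(h)=\mu(h)$ is $\M$-invariant.
\end{lemma}

\begin{proof}
Let $D=h-\mu(h)\mathsf D$ and choose $0\neq X\in V_1\cap\ker D$. Let $\fb$ be either $\g_{D>0}$ or $\g_{D\ge0}\cap X^\perp$, with volume element $v$. Both $v$ and $X\wedge v$ are harmonic. Their factor $\tau$ in $\Lambda[\g,\g]$ is the volume element of $\fb\cap[\g,\g]$. It is killed by $\fu^+$ and has an $\fa$-weight $\nu$.

Let $\Gamma_1=L\,\{\theta\in\M:\theta\nu=\nu\}\,\{\delta_t\}$, and let $S,T$ be the $\Gamma_1$-modules generated by $v$ and $X\wedge v$. They lie in $\Lambda V_1\otimes\Lambda^{(\nu)}$, where $\Lambda^{(\nu)}$ is the sum of the $\fl$-submodules of $\Lambda[\g,\g]$ with highest weight $\nu$. These spaces are stable under $V_1\wedge$ and orthogonal for different $\nu$. By Lemma \ref{dec}, $\M$ fixes $\nu$. Among forms of its degree in $\Lambda[\g,\g]$, the element $\tau$ spans the top eigenspace of $D$. Hence $\M\tau=\pm\tau$. So the sets of derived points with $q(h)>\mu(h)$ and with $q(h)\ge\mu(h)$ are both invariant.
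\end{proof}

\begin{proposition}\label{alt}
One of the following holds.
\begin{enumerate}[(I)]
\item All irreducible $\fl$-submodules of $V_1$ have the same highest weight $\lambda$. In particular, $\fl$ is semisimple or zero, and $\M$ fixes $\lambda$.
\item We have $\dim V_1=2$, and in an orthonormal basis $X,Y$ the group $\Gamma$ consists of monomial matrices. It contains the positive diagonal matrices and an element exchanging the axes.
\end{enumerate}
\end{proposition}

\begin{proof}
Decompose $V_1=\bigoplus_{i=1}^NV^{(i)}$ according to the highest weights $\lambda_i$, which $\M$ permutes transitively. If $N=1$, the center of $\fl$ acts by traceless scalars and we are in case (I). Let $N\ge2$. Lemma \ref{dec}, with $S=V^{(1)}$ and $T$ the kernel of the bracket on $\Lambda^2V^{(1)}$, shows that this kernel is zero. So the midpoint of two distinct weights of $V^{(1)}$ is a derived point. Moreover, $\lambda_1$ has multiplicity one in $V^{(1)}$. Otherwise it would be a derived point, and Lemma \ref{points} would make it $\M$-fixed.

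Suppose first that there are no roots. If $\dim\fa=1$, we are in case (II). Let $\dim\fa\ge2$. For a derived point $q$ and $\theta\in\M$, Lemma \ref{points} gives $\theta q-q\in\R(q-\lambda_i)$ for every $i$. The $\lambda_i$ span $\fa^*$ affinely, so $q$ is $\M$-fixed and hence zero. Then $V_3=0$, and a weight vector in $V_1$ commutes with all weight vectors except the opposite one. This contradicts rigidity.

Now suppose there are roots. If $\gamma$ is simple and $\mu,\mu-\gamma$ are weights of $V^{(1)}$, apply Lemma \ref{points} to $q=\mu-\gamma/2$ and all dominant $h$ with $\gamma(h)=0$. We get $\theta q-q\in\R\gamma$. Evaluating on an $\M$-fixed regular element shows that $\theta q=q$, that is,
\begin{equation}\label{mid}
\mu-\theta\mu=\tfrac12(\gamma-\theta\gamma),\qquad\theta\in\M .
\end{equation}
Choose $\theta$ with $\theta\lambda_1\ne\lambda_1$. By \eqref{mid}, exactly one simple root $\gamma$ has $\ip{\lambda_1}{\gamma}>0$, and $\theta\gamma\ne\gamma$. If $\gamma$ had a neighbour $\gamma'$, then \eqref{mid} for $\lambda_1-\gamma$ and $\gamma'$ would give $\gamma'=\theta\gamma$. Then $\ip{\lambda_1-\theta\lambda_1}{\gamma^\vee}=3/2$, which is impossible. So $\gamma$ belongs to a factor of rank one, and \eqref{mid} gives $\ip{\lambda_1}{\gamma^\vee}=1$. It also shows that the $\lambda_i$ agree on the center of $\fl$, which must vanish. Hence $\fl=\mathfrak{sl}_2(\R)^N$, and $V^{(i)}$ is the standard module of the $i$-th factor, with weights $\pm\gamma_i/2$.

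Take $h$ with $\gamma_1(h)=3$, $\gamma_2(h)=1$ and $\gamma_i(h)=0$ otherwise. Let $\mu=\gamma_2/2$ and $\theta\gamma_1=\gamma_2$. Both $q=(\gamma_1-\gamma_2)/4$ and $q=\gamma_1/6$ satisfy $q(h)=\mu(h)>(\theta q)(h)$, so neither is a derived point. The numbering was arbitrary. Thus distinct $V^{(i)}$ commute and $V_3=0$, again contradicting rigidity.
\end{proof}

\subsection{Relations of Highest Degree}

Let $w_*$ be the largest weight in $H^2(\g)$. It is the largest degree of a relation in a minimal presentation of $\g$.

\begin{lemma}\label{top}
Let $\rho\ne0$ be a $\Gamma$-invariant space of harmonic $2$-forms of weight $w_*$, and fix a Borel subalgebra of $\fl_\C$. It preserves a flag $\C\xi\subsetneq\C\xi+\C b_1$ in $V_1^*\otimes\C$ for which there are $b_j\in V_j^*\otimes\C$ with
\begin{equation}\label{chain}
d_0b_j+\xi\wedge b_{j-1}=0\quad(2\le j<w_*),\qquad d_0b_{w_*}+\xi\wedge b_{w_*-1}\in\rho_\C .
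\end{equation}
In particular, $(\ad X)^{w_*-2}Y\ne0$ whenever $X,Y\in V_1\otimes\C$ satisfy $\xi(X)=1$, $\xi(Y)=0$ and $b_1(Y)\ne0$.
\end{lemma}

\begin{proof}
Let $Z$ be the sum of $\rho$ and the $2$-forms of weight above $w_*$ that are orthogonal to $\ker d_0$. Let $Df\in\Gamma$ and $\omega\in\rho$. Above weight $w_*$, closed invariant $2$-forms are exact. So we can subtract from $f_r^*\omega$ the differentials of $1$-forms of weights $w_*+1,w_*+2,\dots$ until its components of weight above $w_*$ lie in $Z$. Closedness then expresses these components as differential operators applied to the lower ones. By Lemma \ref{pull}, the forms converge to a closed $Z$-valued distribution with lowest component $f^*\omega$.

Suppose that the system $da=0$ on $Z$-valued forms has finite type. Then $f^*\omega$ is polynomial. Summing squares over a basis of $\rho$ shows that $J(Df)^{2w_*/Q}$ is comparable to a nonzero polynomial. Hence $|f(B_R)|\ge cR^Q$ for $R\ge1$, and likewise for $f^{-1}$. Quasisymmetry now gives $|f(B_R)|\le CR^Q$, so the polynomial is bounded and $f$ is Lipschitz. The same holds for $f^{-1}$, contrary to \eqref{H}.

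So $(d_0+\xi\wedge)a=0$ for some $\xi\ne0$ and $0\ne a\in Z_\C$. The lowest component of $a$ is $d_0$-closed and therefore lies in $\rho_\C$. A nilpotent Lie algebra has no cohomology with coefficients in a nontrivial character. Thus $a=(d_0+\xi\wedge)\sum b_j$, which gives \eqref{chain}. We have $\xi\wedge b_1\neq0$, since otherwise the lowest component of $a$ would be exact. As $d_0$ is injective on $V_j^*$ for $j\ge2$, the flags satisfying \eqref{chain} form a closed invariant subvariety. Borel's fixed point theorem provides the flag. Finally, \eqref{chain} gives $b_{w_*-1}((\ad X)^{w_*-2}Y)=\pm b_1(Y)$.
\end{proof}

\section{Caccioppoli Inequalities}\label{s4}

\subsection{Controlled Functions}

Fix $\eta$ and consider $\eta$-quasisymmetric maps $\phi$ with $D\phi\in\Gamma$. Their normalized differentials lie in a compact set. Inequalities between functions on $\Gamma$ are understood for $\hat A$ in such a set, and constants may depend on $\eta$. Put
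\[
W(A)=|(A-I)|_{V_1}|^2+|(A-I)|_{V_1}|^Q,\qquad\cE(\phi,r)=\avg_{B_r}W(D\phi),
\]
and fix $0\le\varphi\in C_c^\infty(B_2)$ with $\varphi=1$ on $B_1$.

\begin{definition}
A Borel function $\Psi$ on $\Gamma$ with $|\Psi|\le C(1+J)$ is \textit{controlled} if there is $R$ with the following property. For every $\varepsilon>0$ there are $\delta,C>0$ such that
\[
\int\varphi\,\Psi(D\phi)\le\varepsilon\,\cE(\phi,R)+C\int_{B_R}|u|^2
\]
whenever the displacement of $\phi$ satisfies $\sup_{B_R}|u|\le\delta$.
\end{definition}

Sums, positive multiples and minorants of controlled functions are controlled. A \textit{null Lagrangian} is a linear combination of functions $A\mapsto\ip{Av}{\omega}$, where $v,\omega$ are harmonic of the same degree and weight. Examples are $1$, $J$ and $\tr(A|_{V_1})$.

\begin{lemma}\label{null}
A null Lagrangian $N$ that vanishes at $I$ together with its differential along $\Gamma$ is controlled.
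\end{lemma}

\begin{proof}
For a term $\ip{Av}{\omega}$ of weight $w$ put $F(r)=\int\varphi\,\phi_r^*\omega\wedge *v$. By Lemma \ref{pull}, $F(0+)=\int\varphi\ip{D\phi\,v}{\omega}$. We first show that
\begin{equation}\label{tele}
|F'(r)|\le C\cE(\phi,R),\qquad0<r\le1 .
\end{equation}
We have $\partial_r\phi_r^*\omega=d\Theta_r$ with $\Theta_r=\phi_r^*(i_{\partial_r\phi_r}\omega)$, so $F'(r)=-\int d\varphi\wedge\Theta_r\wedge *v$. Only components of $\Theta_r$ of weight $w'\le w-1$ contribute. At $x$ they equal $r^{w-1-w'}$ times those of the form $\Theta$ computed at the origin and at scale one for $\psi(y)=\delta_{1/r}\phi(x\,\delta_ry)$. By Fubini's theorem it suffices to prove $|\Theta|\le C\cE(\psi,R_0)$, where $B_{R_0}$ contains a box around $B_1$.

If $\avg_{B_{R_0}}J(D\psi)\ge2$, this follows from $|\Theta|\le C(\avg_{B_{R_0}}J(D\psi))^{w/Q}$. Otherwise we translate $\psi$ so that its displacement $\tilde u$ is bounded and satisfies \eqref{poinc} on $B_{R_0}$. Now $\Theta$ is a combination, with bounded coefficients, of the scale derivatives of the moments. These are the integrals $\int kP(\psi)$ with $k=\partial_r(r^{-Q}\chi\circ\delta_{1/r})|_{r=1}$, and $k$ annihilates polynomials up to a large degree. Write $P(\psi(y))=P(y)+P'(y)\tilde u(y)+O(|\tilde u(y)|^2)$. The first term contributes nothing, and $kP'$ annihilates all contact fields. By Lemma \ref{finite}, \eqref{quad} and \eqref{poinc},
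\[
|\Theta|\le C\int_{B_{R_0}}\big(|\cL\tilde u|+|\tilde u|^2\big)\le C\cE(\psi,R_0).
\]
This proves \eqref{tele}.

Now let $F$ be the sum over the terms of $N$, and fix $r$. Taylor expansion in the moments gives $F(r)=\int k_r\cdot u+O_r(\int_{B_3}|u|^2)$ for a test function $k_r$ supported in $B_3$. The linearization of $\phi\mapsto\phi_r$ at the identity reproduces polynomial displacements of bounded degree, by the choice of $\chi$. For a contact field $z$ with local flow $\Phi_t$ we therefore have
\[
\int k_r\cdot z=\frac d{dt}\Big|_{t=0}\int\varphi\,N(D\Phi_t)=0 .
\]
Lemma \ref{finite} and \eqref{quad} give $|\int k_r\cdot u|\le C_r\|u\|_{L^2(B_R)}\cE(\phi,R)^{1/2}$. Together with \eqref{tele},
\[
\int\varphi\,N(D\phi)\le Cr\,\cE(\phi,R)+C_r\int_{B_R}|u|^2 .
\]
Choose $r$ with $Cr\le\varepsilon$.
\end{proof}

For $0<w<Q$ we write $j_w(J)=1+\frac wQ(J-1)-J^{w/Q}$. Each of these functions is comparable to $\min(|J-1|,|J-1|^2)$. The next proof follows the blow-up scheme of Evans \cite{E}.

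\begin{proposition}\label{liou}
If $\min(1,J)|p|^2$ is controlled for every $\eta$, then every quasisymmetric map of $G$ is affine.
\end{proposition}

\begin{proof}
Let $k=\dim V_1$ and $t=J^{1/Q}$. Lemma \ref{null} applies to
\[
1+\frac{J-1}Q-\frac{\tr(A|_{V_1})}k=j_1(J)+\frac t{2k}\Big(|(\hat A-I)|_{V_1}|^2-\tr\big((e^{2p}-I)|_{V_1}\big)\Big),
\]
where we use the Hilbert--Schmidt norm. The subtracted term is $O(t|p|^2)$. It is at most $\frac12j_1(J)+C\min(1,J)|p|^2$, since $j_1$ dominates it for very small and very large $t$. Hence $W$ is controlled:
\begin{equation}\label{cacc}
\cE(\phi,1)\le\varepsilon\,\cE(\phi,R)+C_\varepsilon\int_{B_R}|u|^2\qquad\text{if }\sup_{B_R}|u|\le\delta_\varepsilon .
\end{equation}

We claim that there is $\vartheta\in(0,1)$ such that, if $\cE(\phi,1)=e^2$ is small enough, then
\begin{equation}\label{decay}
\cE(A\phi,\vartheta)\le e^2/4\quad\text{for some }A\in\Gamma\text{ with }|A-I|\le Ce .
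\end{equation}
Take any sequence $\phi^i$ with $0<e_i\to0$, translated so that the displacements $u^i$ have mean zero on $B_1$. By \eqref{poinc} and equicontinuity, $u^i\to0$ uniformly on $B_1$. By Rellich's theorem \cite{HaK}, a subsequence of $u^i/e_i$ converges in $L^2_{\rm loc}(B_1)$ to some $z$. By \eqref{quad} we have $\cL z=0$, so $z$ lies in a fixed bounded set of polynomial contact fields.

Split $z=z'+z''$, where $z'_j$ contains the terms of $z_j$ of homogeneous degree at most $j$. Both parts are contact fields. The flow of $z'$ is affine, because $z_1'$ has constant horizontal derivative. Composing $\phi^i$ with this flow at time $-e_i$ gives maps $\tilde\phi^i$ with $\cE(\tilde\phi^i,1)\le Ce_i^2$ and $\tilde u^i/e_i\to z''$. Put $m(r)=\limsup e_i^{-2}\cE(\tilde\phi^i,r)$. Since $\delta_{1/r}z''(\delta_rx)=O(r)$, rescaling \eqref{cacc} with $\varepsilon=1/2$ gives
\[
m(r)\le\tfrac12m(Rr)+Cr^2,\qquad Rr\le\tfrac12 .
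\]
So $m(r)\to0$ at a rate independent of the sequence. This proves \eqref{decay} by contradiction. Here and below we enlarge $\eta$ once, to allow composition with automorphisms near $I$. Iterating \eqref{decay} and summing the corrections, we obtain $\cE(\phi,\vartheta^l)\le Ce^2$ for all $l\geq 0$.

Finally, let $Df\in\Gamma$ and $g\in G$, and put $\phi(y)=f(g\,f^{-1}(y))$. Since $d(gx,x)=o(|x|)$, quasisymmetry gives $d(\phi(y),y)=o(|y|)$. Thus $\delta_{1/r}\phi\,\delta_r\to\mathrm{id}$ locally uniformly as $r\to\infty$. As $W\le C(1+J)$, the numbers $\cE(\phi,r)$ stay bounded, and \eqref{cacc} shows that they tend to zero. Starting the iteration at scale $\vartheta^{-l}r$ and letting $l\to\infty$ gives $\cE(\phi,r)=0$ for every $r$. Hence $Df(gx)=Df(x)$ almost everywhere. Since $g$ was arbitrary, $Df$ is constant.
\end{proof}

\subsection{Extremal Forms}

For the rest of this section we are in case (I). We call an ideal $\fl'\subset\fl$ \textit{controlled} if $\min(1,J)|p'|^2$ is controlled, where $p'$ is the component of $p$ in $\fl'$.

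\begin{definition}
A harmonic unit form $v$ of pure degree and weight is \textit{extremal} if $\fu^+v=0$, if $v$ has an $\fa$-weight $\nu\ne0$, and if $\M_\nu=\{\theta\in\M:\theta\nu=\nu\}$ preserves $\R v$. It is \textit{positive} if $\M_\nu$ fixes $v$.
\end{definition}

The weight $w$ of an extremal form satisfies $0<w<Q$. Let $\fl(\nu)$ be the sum of the simple ideals on which $\nu$ is nonzero, and $L(\nu)$ its group. In each of these ideals choose a simple root $\gamma$ with $\ip\nu\gamma>0$ and a unit vector $e_\gamma\in\fl_{-\gamma}$. Define
\[
\Delta(A)=\ip{Av}v,\qquad\sigma(A)=\big(\ip{Av}{e_\gamma v}/\Delta(A)\big)_\gamma .
\]
Write $A\in L\,\theta\,\{\delta_t\}$ with $\theta\in\M$. If $\theta\nu\ne\nu$, then $Av$ is orthogonal to the $\fl$-module generated by $v$. Otherwise $A$ acts on the flag manifold $\mathcal F=L\cdot\R v$. In that case $\Delta(A)\neq0$ exactly when $\R Av$ is in the open Bruhat cell, and then
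\begin{equation}\label{cell}
Av=\Delta(A)\,nv,\qquad n\in\exp(\fu^-\cap\fl(\nu)) .
\end{equation}
Fix a smooth compactly supported probability density $dm$ on $L(\nu)$, invariant under $g\mapsto(g^T)^{-1}$ and bi-invariant under $K\cap L(\nu)$. We write $\Delta^g(A)=\Delta(g^{-1}Ag)$, and similarly $\sigma^g$. A product of $\Delta$ with a bounded function of $\sigma$ is zero where $\Delta=0$.

\begin{lemma}\label{jensen}
If $\int\Delta^g\min(1,|\sigma^g|^2/\kappa^2)\,dm(g)$ is controlled for every $\kappa>0$, then $\fl(\nu)$ is controlled.
\end{lemma}

\begin{proof}
Let $Z$ be the centralizer of $\fl(\nu)$ in $\Gamma$. It acts on $v$ by $\pm J^{w/Q}$, and its Lie algebra is complementary to $\fl(\nu)$. The functional $Y\mapsto\int\ip{g^{-1}Ygv}v\,dm$ on $\fl(\nu)$ is invariant under transposition and under $K\cap L(\nu)$, so it vanishes. By Lemma \ref{null}, $1+\frac wQ(J-1)-\int\Delta^g\,dm$ is controlled. Adding the hypothesis, so is
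\[
j_w(J)+J^{w/Q}\big(1-I_\kappa(\hat A)\big),\qquad I_\kappa=\int|\Delta^g|\,\big(1-|\sigma^g|^2/\kappa^2\big)_+\,dm .
\]
The component of $p$ in $\fl(\nu)$ vanishes on $Z$. It therefore suffices to show that $1-I_\kappa(\hat A)\ge c\operatorname{dist}(\hat A,Z)^2$ for small $\kappa$.

Near $Z$ write $\hat A=e^Yz$ with $Y\in\fl(\nu)$ and $z\in Z$. Then $\int|\Delta^g|\,dm=1+O(|Y|^2)$. The linear part of $\sigma$ vanishes on no simple ideal of $\fl(\nu)$, so $|\sigma^g|\ge c|Y|$ on a set of measure at least $c$. Hence $I_\kappa\le1+C|Y|^2-c\min(1,|Y|^2/\kappa^2)$. This gives the estimate on a fixed neighbourhood of $Z$ for all small $\kappa$.

Outside that neighbourhood, Dini's theorem gives $I_\kappa\to0$ uniformly, provided that $\{g:\Delta^g(A)\ne0,\ \sigma^g(A)=0\}$ is a null set for $A\notin Z$. Suppose this set is not null. Then $A$ acts on $\mathcal F$, and by analyticity $\ip{g^{-1}Agv}{e_\gamma v}=0$ for all $g$. Multiplying $g$ on the right by $\exp\fu^+$, we see that $\ip\cdot{e_\gamma v}$ vanishes on the Schubert cell through $\R\,g^{-1}Agv$. The closure of this cell cannot contain the cell of the reflection $s_\gamma$, since the closure of the latter contains $\R\exp(e_\gamma)v$. So $s_\gamma$ does not occur in the corresponding Weyl group element.

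This means that $\pi_\gamma(Ax)=\pi_\gamma(x)$ for all $x\in\mathcal F$, where $\pi_\gamma$ is the projection to the flag manifold of the maximal parabolic subgroup omitting $\gamma$. Thus $g$ and $AgA^{-1}$ act alike on each of these flag manifolds. Hence $A\in Z$.
\end{proof}

\begin{lemma}\label{pos}
If $v$ is a positive extremal form, then $\fl(\nu)$ is controlled.
\end{lemma}

\begin{proof}
The Bruhat decomposition gives $\Delta\ge0$ on $\Gamma$. Fix one of the chosen roots $\gamma$, and let $\Omega=\sum e_a^2$ for an orthonormal basis of $\fl_{-\gamma}$. The function $n\mapsto\Delta(s_\gamma^{-1}n)$ on $\exp(\fl_{-\gamma}+\fl_{-2\gamma})$ is nonnegative, not identically zero, and zero at the identity. By the strong maximum principle it is not annihilated by the sub-Laplacian $\Omega$. Hence $\Omega v\neq0$.

In \eqref{cell}, let $e'$ and $e''$ be the components of $\log n$ in $\fl_{-\gamma}$ and $\fl_{-2\gamma}$. Then $\ip{nv}{\Omega v}=\frac12\ip{e'^2v}{\Omega v}+\ip{e''v}{\Omega v}$. The last term is zero, because $[e_a^T,[e_a^T,e'']]$ centralizes $\fa$ and is orthogonal to it, and so kills $v$. The first term is an $\M^0$-invariant quadratic form in $e'$ with trace $\frac12|\Omega v|^2$. Since $\M^0$ is irreducible on $\fl_{-\gamma}$, it equals $c|e'|^2$.

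Summing over $\gamma$ gives a nonnegative null Lagrangian that vanishes at $I$ and dominates $c\Delta|\sigma|^2$. Average its conjugates and apply Lemmas \ref{null} and \ref{jensen}.
\end{proof}

\subsection{Counting Sheets}\label{sheets}

Let $\fl'$ be a simple ideal of $\fl$, and let $h\in\fa\cap\fl'$ be dominant and regular in $\fl'$. The derivation $h-\lambda(h)\mathsf D$ is nonpositive. Its kernel $\ff$ is the subalgebra generated by $E=\ff\cap V_1$, and $\ff^\perp$ is an ideal. Thus $G=F'\rtimes F$, with projection $\pi:G\to F$. The volume element $v$ of $\ff$ is extremal, with $\fl(\nu)=\fl'$ and $\Delta(A)=\det(\pi A|_\ff)$. It need not be positive. To deal with the signs we use power sums over sheets, a device from the theory of holomorphic chains \cite{HS}.

\begin{lemma}\label{sheet}
If $\dim E\ge3$, or if $\dim E=2$ and $[E,E]=0$, then $\fl'$ is controlled.
\end{lemma}

\begin{proof}
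\textit{Step 1: slopes are conformal.} Let $e=e_\gamma$ and $P=\pi e^T:V_1\to E$. For $e'\in\fl_{-\gamma}$, the element $[e'^T,e']\in\fa\cap\fl'$ acts on $E$ by $c|e'|^2$. By polarization, $e^Te'|_E$ has symmetric part $c\ip e{e'}I$.

If $\Delta(A)\ne0$, then $A\ff=n\ff$ by \eqref{cell}. So $P=e^Te'\pi$ on $AE$, where $e'$ is the component of $\log n$ in $\fl_{-\gamma}$. We call $e^Te'|_E$ the \textit{slope} of $A$. The number $\sigma(A)$ is a fixed multiple of its trace. Let $X\in E_\C$ satisfy $\ip XX=0$, and put $\zeta=\ip{P\,\cdot}X\in V_1^*\otimes\C$. We claim that
\begin{equation}\label{van}
\zeta\wedge i_Xv\ \text{ vanishes on }A\ff\text{ for every }A\in\Gamma .
\end{equation}
On $n\ff$ this form equals $\ip{e^Te'X}X\,v=0$. By density, the claim holds when $A$ normalizes $\fl'$. Otherwise $AE$ is an $\fl'$-module, so by Weyl symmetry $\pi|_{AE}$ has rank at most $\frac12\dim E$. The claim follows if the corank is at least two. In the remaining case $\dim E=2$ and $AE$ is the standard module of $\fl'=\mathfrak{sl}_2(\R)$. Then $V_1=\R^2\otimes\R^2$, and $\Lambda^2V_1$ is generated by $\Lambda^2E$ and $\Lambda^2AE$. This would make $G$ abelian.

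\textit{Step 2: power sums.} Choose balls $\pi(\overline{B_2})\subset O\Subset O'\subset F$, and let the displacement of $\phi$ be small on a large ball. For $x'$ in a fixed bounded part of $F'$ and $z\in O'$, put
\[
\tau(z)=\pi\phi(x'z),\qquad y(z)=Pu_1(x'z)=P\big(\phi(x'z)_1\big)-Px_1' .
\]
Let $g\in C_c^\infty(O)$. Apply \eqref{stokes} to $a=(g\circ\pi)\zeta^k\,i_Xv$ and $c=g'(x')g''(z)*v$, where $g'$ is an arbitrary test function and $g''\in C^\infty_c(O')$ equals one near the support of $g\circ\tau$. By \eqref{van}, Fubini's theorem and the binomial theorem, almost every $x'$ satisfies
\begin{equation}\label{mom}
\int_{O'}(Xg)(\tau(z))\,\ip{y(z)}X^k\,\Delta(D\phi(x'z))\,dz=0
\end{equation}
for all $g$, all $k\geq0$ and all isotropic $X$. Fix such an $x'$.

The set where $D\phi$ exists and $\Delta\ne0$ is a countable union of pieces on which $\tau$ is bi-Lipschitz, with Jacobian $|\Delta|$. By the area formula \cite{Ma}, almost every $z\in O$ has finitely many preimages $z'$ in this set. Define
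\[
\mu_z=\sum_{\tau(z')=z}\operatorname{sgn}\Delta(D\phi(x'z'))\,\delta_{y(z')},\qquad S_k(z,X)=\int_E\ip yX^k\,d\mu_z(y),
\]
where $\delta_y$ is a point mass. Then \eqref{mom} says that $XS_k(\cdot,X)=0$. On each piece, the differential of $y\circ\tau^{-1}$ is the slope. Two functions have the same differential almost everywhere on the set where they agree. So, for almost every $z$, preimages with the same $y$ have the same slope.

\textit{Step 3: the sheets are regular.} Let $\dim E\ge3$. The isotropic cone is irreducible and spans $E_\C$. Hence $XS_k(\cdot,X)=0$ is a system of finite type on $F$, and $S_k$ is polynomial in $z$.

Consider the Hankel determinants $\det(S_{i+j})_{0\le i,j<r}$. At $z$ they vanish when $r$ exceeds the number of atoms of $\mu_z$, and they are nonzero for generic $X$ when $r$ equals it. By analyticity, this number is a constant $r$ almost everywhere. Solving the Hankel system gives the monic polynomial whose roots are the values $\ip yX$ at the atoms. Near a generic $(z,X)$ its roots are simple and analytic. They are linear in $X$, and their masses are analytic and integer valued, hence constant. Locally, therefore,
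\begin{equation}\label{atoms}
\mu_z=\sum_{j=1}^rm_j\delta_{y_j(z)}\quad\text{almost everywhere,}
\end{equation}
with $y_j$ analytic. The differentials of the $y_j$ are slopes, so $y_j$ solves the system with $k=1$ and is a polynomial of degree bounded in terms of $F$. By analytic continuation of the $S_k$, \eqref{atoms} holds on all of $O$. Equivalence of norms in finite dimensions gives
\begin{equation}\label{inv}
\int\varphi(x'z)\sum_j|m_j||\nabla y_j|^2\,dz\le C\int_O\sum_j|m_j||y_j|^2\,dz,
\end{equation}
where $\nabla$ is the horizontal gradient and $C$ does not depend on $r$.

If $\dim E=2$, then $F=\C$ and the $S_k$ are holomorphic. The same argument gives \eqref{atoms} locally outside a discrete set, with bounded holomorphic $y_j$. The function $\sum|m_j||y_j|^2$ extends subharmonically across that set. Testing its Laplacian with $\varphi$ gives \eqref{inv} again.

\textit{Step 4: conclusion.} Let $q=\min(1,\sigma^2/\kappa^2)$, so that $|\Delta|q\le CW$. In $\int\varphi(x'z)\Delta q\,dz$ we replace $\varphi(x'z)$ by $\varphi(x'\tau(z))$, at a cost of $C\sup|u|\int_{O'}W$. By the area formula and Step 2, the new integral equals $\int\varphi(x'z)\sum m_jq_j\,dz$, where $q_j\le C|\nabla y_j|^2$ is the value of $q$ on the $j$-th sheet. By \eqref{inv} and the area formula, it is at most
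\[
C\int_{O'}|u|^2|\Delta|\le C\int_{O'}|u|^2+C\sup|u|^2\int_{O'}W .
\]
Integrating over $x'$ shows that $\Delta q$ is controlled. The estimate applies uniformly to $g^{-1}\phi g$ and $\varphi\circ g$ for $g$ in the support of $m$. Lemma \ref{jensen} completes the proof.
\end{proof}

\section{Rigidity of Quasiconformal Maps}\label{s5}

\subsection{Preliminary Results}

We now find positive extremal forms where Lemma \ref{sheet} does not apply. In the next two lemmas we are in case (I), and the $\lambda$-weight space of $V_1$ is a line $\R X$. Then $V_1$ is an absolutely irreducible $\fl$-module and $\M X=\pm X$. We work in $\fn=\fu^-\ltimes\g$. For a simple root $\gamma$, let $m_\gamma$ be the largest $m$ with $(\ad X)^m\fl_{-\gamma}\ne0$.

Consider a flag in Lemma \ref{top} for the negative Borel subalgebra. In it, $\xi$ is dual to $X$, and $b_1$ is dual to $e_{-\beta}X$ for a simple root $\beta$ of $\fl_\C$. Consequently
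\begin{equation}\label{wm}
w_*\le1+\max_\gamma m_\gamma .
\end{equation}

\begin{lemma}\label{m2}
If $m_\gamma\ge2$, there is a positive extremal form with $\nu=a\lambda-b\gamma$ for some $a,b>0$.
\end{lemma}

\begin{proof}
Let $\M'$ be the stabilizer of $\gamma$ in $\M$. It equals $\M_\nu$ for every such $\nu$. It suffices to find a nonzero $\M'$-fixed class in $H_*(\fn)$ whose $\fa$-weight $\nu=a\lambda-b\gamma$ is dominant and nonzero. Indeed, the Hochschild--Serre spectral sequence then gives such a class in some $H_j(\fu^-,H_*(\g))$. Its weight for a full Cartan subalgebra is $\nu$ extended by zero, which is dominant. By Kostant's theorem \cite{Ko}, this weight is $w(\mu+\varrho)-\varrho$, where $\mu$ is dominant, $\varrho$ is the half sum of the positive roots and $w$ has length $j$. Hence $j=0$, and $H_0(\fu^-,H_*(\g))$ is the space of harmonic forms killed by $\fu^+$.

Write $m=m_\gamma$, $k=\ip\lambda{\gamma^\vee}$ and $T=\ad X$, and let $(e_i)$ be an orthonormal basis of $\fl_{-\gamma}$. Put
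\[
z=\sum_i[T^{m-1}e_i,T^me_i],\qquad z'=\sum_i[T^{m-2}e_i,T^me_i],\qquad\text{so that }Tz'=z .
\]

Suppose $z=0$. Then $X\wedge\sum T^{m-1}e_i\wedge T^me_i$ is a nonzero cycle. It is $\M'$-fixed, since $X$ occurs $2m$ times. It has $\mathsf D$-degree $2m$ and $\fa$-weight $\nu=2m\lambda-2\gamma$. A chain with these data has at most two factors other than $X$, so the cycle is not a boundary. Since $2mk\ge4$, the weight $\nu$ is dominant. It vanishes only if $m=2$ and $\lambda=\gamma/2$, which means $G=\mathbb H_1$.

Suppose $z\ne0$. Then $z'\neq0$ is $\M'$-fixed, of $\mathsf D$-degree $2m-2$ and $\fa$-weight $\nu'=(2m-2)\lambda-2\gamma$. Consider the $\M'$-fixed chains in $\Lambda\fn$ whose pair of degree and weight is an integer multiple of $(2m-2,\nu')$. They form a subcomplex. It has Euler characteristic zero, because its elements with and without the factor $z'$ correspond to each other. The multiple $0$ contributes only the constants. So there is a fixed class of weight $j\nu'$ with $j\ge1$.

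It remains to see that $\nu'$ is dominant and nonzero. If $k=1$, then $\R X+\fl_{-\gamma}X$ is the standard module of $\mathfrak{sl}_2(\R)$. The free Lie algebra on it is irreducible in degrees three and four, so $m\le3$ would force $z=0$. Hence $(2m-2)k\ge4$ and $\nu'$ is dominant.

If $\nu'=0$, then $m=2$, $\lambda=\gamma$, and $\fl$ has rank one. Here $2\gamma$ is not a root, since otherwise $X$ would be a highest vector of nonintegral weight for a subalgebra $\mathfrak{su}(2,1)$. So $\fl=\mathfrak{so}(l,1)$ and $V_1=\R^{l,1}$ with $l\ge2$. The module $\Lambda^2V_1$ is irreducible, so there are no quadratic relations. The cubic part of the free Lie algebra is the sum of a copy of $V_1$ and an irreducible traceless part. The latter vanishes in $\g$ because $m=2$, and the former survives because $z\neq0$. By \eqref{wm} there are no further relations. Then $\g$ maps onto the infinite-dimensional subalgebra of $\mathfrak{so}(l+1,1)[t]$ generated by $tV_1$, where $\mathfrak{so}(l+1,1)=\fl\oplus V_1$. This is impossible.
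\end{proof}

\begin{lemma}\label{m1}
If $\fl$ is simple and $m_\gamma\le1$ for all $\gamma$, there is a positive extremal form.
\end{lemma}

\begin{proof}
By \eqref{wm}, all relations are quadratic. They include the $\Gamma$-module $\mathcal S\subset\Lambda^2V_1$ generated by the spaces $X\wedge\fl_{-\gamma}X$. Let $\rho$ be its orthogonal complement among the harmonic $2$-forms. If $\rho\ne0$, Lemma \ref{top} gives a nonzero form $\xi\wedge b_1\in\mathcal S_\C$ lying in $\rho_\C+\operatorname{im}d_0$, which is impossible. So $\mathcal S$ generates all relations.

Consequently the semidirect product of $\g_\C$ with the negative nilpotent part of $\fl_\C$ is generated by $X$ and the $e_{-\beta}$ subject to Serre relations. The diagram is that of $\fl_\C$ with one node $\beta_0$ added, and $\ip\beta{\beta_0^\vee}\in\{0,-1\}$. The algebra is finite-dimensional, so the diagram is of finite type and $\g_\C$ is the nilradical of the parabolic subalgebra belonging to $\beta_0$.

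Since $\M^0$ fixes $X$, the complex highest weight of $V_1$ is supported on the white nodes of the Satake diagram and is invariant under its arrows. If $\fl_\C$ is not simple, the enlarged diagram thus has a symmetry fixing only $\beta_0$. Then $\beta_0$ is the middle node in type $A$, and $G$ is abelian. So $\beta_0$ is an end node. We discard the end nodes giving abelian or Heisenberg groups, as well as the short end nodes of $B_l$ and $G_2$, which violate the condition on $\beta_0^\vee$. Four cases remain, and in each of them the Satake diagram forces $\fl$ to be split:
\[
(\mathfrak{sl}_7,\Lambda^3\R^7)\text{ in }E_7,\quad(\mathfrak{sl}_8,\Lambda^3\R^8)\text{ in }E_8,\quad(\mathfrak{so}(7,7),\R^{64})\text{ in }E_8,\quad(\mathfrak{so}(4,3),\R^8)\text{ in }F_4 .
\]
No nontrivial diagram automorphism of $\fl$ fixes $\lambda$. Hence $\M$ acts on $\g$ by sign characters of the enlarged root lattice. For dominant $h$ and real $t$, the volume element of $\g_{h-t\mathsf D>0}$ is harmonic and killed by $\fu^+$. It is $\M$-fixed if the sum of its roots is twice a lattice element. The following choices have this property and have $\nu\neq0$.
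\begin{itemize}
\item In the first two cases take $\Lambda^3\R^5$. The sum is $6(\epsilon_1+\dots+\epsilon_5)$, and the lattice consists of the integer vectors with coordinate sum divisible by three.
\item In the third case take the eight half-spin weights whose first three coordinates equal $\frac12$. They form four pairs with the same sum.
\item In the last case the roots of $V_1$ are $\frac12(1;\pm1,\pm1,\pm1)$, and those of $V_2$ are $(1;0)$ and $(1;\pm\epsilon_i)$. Take $h=(4,2,1)$ and $t=0$. The sum is $(5;3,1,1)$, and half of it lies in the root lattice of $F_4$. \qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{two}
In case (II), the function $\min(1,J)|p|^2$ is controlled.
\end{lemma}

\begin{proof}
The algebra $\g$ is bigraded by the degrees in $X$ and $Y$. Let $T=\ad X$, and let $m$ be maximal with $T^mY\ne0$. By symmetry $m\ge2$, as $G\ne\mathbb H_1$. So there are no relations of degree at most three. Put $z=[T^{m-1}Y,T^mY]$ and $z'=[T^{m-2}Y,T^mY]$. As in Lemma \ref{m2}, we get a harmonic unit form $v$ of bidegree $(2m,2)$ if $z=0$, and of bidegree $j(2m-2,2)$ with $j\geq1$ if $z\ne0$.

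In the second case $m\ge3$. Indeed, if $m=2$, then Lemma \ref{top} gives $w_*\le4$. Since $z'\ne0$, the only relations would be $(\ad X)^3Y=(\ad Y)^3X=0$. These define the infinite-dimensional positive part of affine $\mathfrak{sl}_2$.

So the two degrees of $v$ are even and distinct. Let $w$ be their sum and $\nu\ne0$ the $\fa$-weight of $v$. If $\theta\in K$ exchanges the axes, then $\bar v=(v+\theta v)/\sqrt2$ is $K$-fixed. By Lemma \ref{null}, the function
\begin{equation}\label{cosh}
\ip{A\bar v}{\bar v}-1-\tfrac wQ(J-1)=J^{w/Q}\big(\cosh\nu(p)-1\big)-j_w(J)
\end{equation}
is controlled.

There is also a harmonic unit form $v_0$ of bidegree $(i,i)$ with $0<2i<Q$. If $\g$ vanishes in bidegree $(2,2)$, take the corresponding relation. Otherwise the generating polynomial of the Euler characteristics in bidegrees $(i,i)$ is divisible by $(1-q)(1-q^2)$, so it differs from $1\pm q^{Q/2}$. Now $1+\frac{2i}Q(J-1)-\ip{Av_0}{v_0}$ is controlled and is at least $j_{2i}(J)$. Adding a large multiple of it to \eqref{cosh} proves the lemma.
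\end{proof}

\subsection{Main Result}

\begin{theorem}\label{main}
Let $G$ be a stratified Lie group that is neither abelian nor a Heisenberg group. Every quasiconformal homeomorphism of $G$ is bi-Lipschitz.
\end{theorem}

\begin{proof}
If not, \eqref{H} holds by Theorem \ref{known}(b). We show that $\min(1,J)|p|^2$ is controlled for every $\eta$, so that Proposition \ref{liou} contradicts \eqref{H}. By Proposition \ref{alt} and Lemma \ref{two}, we may assume that we are in case (I). We must control each simple ideal $\fl'$ of $\fl$. Let $E$ and $\ff$ be as in Subsection \ref{sheets}. Every other simple ideal preserves $E$ and acts nontrivially on it, since $\lambda$ is nonzero on that ideal.

If $\dim E\ge3$, or if $\dim E=2$ and $E$ is abelian, Lemma \ref{sheet} applies.

If $\dim E=1$, then $\fl=\fl'$. Lemma \ref{m2} or Lemma \ref{m1} gives a positive extremal form, and Lemma \ref{pos} applies.

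Finally, let $\dim E=2$ and $[E,E]\ne0$. If $\fl\ne\fl'$, another ideal acts on $E$ as $\mathfrak{sl}_2(\R)$. Then the $\lambda$-weight space is a line, and the root $\gamma$ of that ideal has $m_\gamma\ge2$. Lemma \ref{m2} gives a positive extremal form with $\fl'\subset\fl(\nu)$. If $\fl=\fl'$, then $\M$ acts orthogonally on $E$. A rotation fixes $[E,E]$, and a reflection fixes a vector in $E$. Hence
\[
\sum_k(-1)^k\dim H_k(\ff)^{\M}=\int_\M\det(I-\theta|_\ff)\,d\theta=0 .
\]
So $\ff$ has an $\M$-fixed harmonic form of positive degree. It is harmonic for $\g$, since $\ff^\perp$ is an ideal. It is killed by $\fu^+$, and its $\fa$-weight is a positive multiple of $\lambda$. It is therefore a positive extremal form. In both cases Lemma \ref{pos} applies.
\end{proof}

\section{Geometric Embeddings and Isomorphisms}\label{s6}

Let $0\le\alpha<1$ and $r(x)=\frac1{10}(1+|x|)^\alpha$. Choose a maximal disjoint family of balls $B(\xi_i,r(\xi_i)/10)$, $i\in I$. The balls $Q_i=B(\xi_i,r(\xi_i))$ form a generalized $\alpha$-covering $\cQ^\alpha(G)$, and any two such coverings are equivalent \cite[Section 3]{B}. The chain metric $d_\alpha$ satisfies
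\begin{equation}\label{metric}
1+d_\alpha(x,y)\asymp1+\frac{d(x,y)}{(1+|x|+|y|)^\alpha}.
\end{equation}
Indeed, at large scales $d_\alpha$ is comparable to the length metric with density $(1+|x|)^{-\alpha}$. Let $|x|\ge|y|$. The density is essentially constant on $B(x,(1+|x|)/2)$. If $y$ lies outside this ball, then leaving the ball and travelling through the origin both cost about $(1+|x|)^{1-\alpha}$.

\begin{theorem}\label{cover}
Let $G,H$ be stratified Lie groups and $0\le\alpha_1,\alpha_2<1$.
\begin{enumerate}[(a)]
\item If $\cQ^{\alpha_1}(G)$ embeds quasi-isometrically into $\cQ^{\alpha_2}(H)$, there is an injective graded homomorphism $G\to H$. The converse holds if $\alpha_1=\alpha_2$.
\item The two coverings are quasi-isometric if and only if $G\simeq H$ and either $\alpha_1=\alpha_2$ or $G$ is abelian or a Heisenberg group.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\kappa=(1-\alpha_1)/(1-\alpha_2)$. By \eqref{metric}, a quasi-isometric embedding $\Phi$ satisfies $1+|\Phi x|\asymp(1+|x|)^\kappa$. Using \eqref{metric} again and the Arzel\`a--Ascoli argument, the maps $\delta_{R^{-\kappa}}\Phi\,\delta_R$ subconverge as $R\to\infty$ to a map $f$ with $f(0)=0$ and
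\begin{equation}\label{stretch}
d(fx,fy)\asymp(|x|+|y|)^{\kappa-1}d(x,y).
\end{equation}
It is onto if $\Phi$ is a quasi-isometry. Conversely, any such $f$ is a quasi-isometric embedding of the coverings.

Away from $0$ the map $f$ is locally bi-Lipschitz, so its Pansu differential is an injective graded homomorphism \cite{P}. Such a homomorphism satisfies \eqref{stretch} with $\kappa=1$. This proves (a), and shows that quasi-isometric coverings have isomorphic groups. If $f$ is onto and $\kappa\ne1$, then $f$ is quasiconformal and not bi-Lipschitz. Theorem \ref{main} now gives the necessity in (b).

For sufficiency we need a homeomorphism satisfying \eqref{stretch} for each $\kappa>0$. On $\R^n$ take $|x|^{\kappa-1}x$. Radial stretch maps of Heisenberg groups are known \cite{Mi,BFP}, and we include a construction. Let $\vartheta$ be the contact form, $Z$ the generator of the dilations, and $\rho$ the logarithm of a smooth homogeneous norm. Let $Y$ be the contact field on $\mathbb H_n\setminus\{0\}$ with $\vartheta(Y)=\rho\,\vartheta(Z)$. Then $Y-\rho Z$ is dilation invariant. In polar coordinates its flow solves $\dot\rho=\rho+a(\omega)$, $\dot\omega=b(\omega)$, with $\omega$ in the compact unit sphere. So $Y$ is complete, and its flow at time $\log\kappa$ is a contact diffeomorphism $f$ with $f\delta_t=\delta_{t^\kappa}f$. Homogeneity and compactness give \eqref{stretch}.
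\end{proof}

Now let the step be at most two. Left translations are then affine maps of $\R^n$, so $Q_i=A_i(B_1)$ is a structured covering. It has a bounded admissible partition of unity $(\psi_i)$ supported in the sets $A_i(B_{3/4})$ \cite{BN}. For $1\le p,q\le\infty$, the space $M^{s,\alpha}_{p,q}(G)$ is normed by the $\ell^q(I)$-norm of $w_i\|\mathcal F^{-1}(\psi_i\hat f)\|_{L^p}$, where $w_i=(1+|\xi_i|)^s$.

A bounded injective linear map $T$ between two such spaces is a \textit{geometric embedding} if there is a quasi-isometric embedding $\Phi$ of the coverings with the following property. Whenever $\hat f$ is supported in $Q_i$, the support of $\widehat{Tf}$ is within uniformly bounded chain distance of $\Phi(\xi_i)$. This is the notion of \cite{BL,B}, with the order of the neighbourhoods in their definition kept fixed. A \textit{geometric isomorphism} is a bijection that is a geometric embedding in both directions. Its map $\Phi$ is coarsely onto, as one sees by writing $g=TT^{-1}g$ for $g$ with spectrum in one set of the covering.

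\begin{proposition}\label{lift}
Let $G,H$ have step at most two. Every quasi-isometric embedding $\cQ^{\alpha_1}(G)\to\cQ^{\alpha_2}(H)$ comes from a geometric embedding $M^{s_1,\alpha_1}_{p,q}(G)\to M^{s_2,\alpha_2}_{p,q}(H)$, and every quasi-isometry comes from a geometric isomorphism.
\end{proposition}

\begin{proof}
Write $M=M^{s,\alpha}_{p,q}(G)$ and $Y=\ell^q(I;\ell^p)$. Call an operator \textit{local} if its output at $i$ depends only on its input within a fixed chain distance of $i$. We write $\cong$ for isomorphisms that are local in both directions, and show that $M\cong Y$ by Pe{\l}czy\'nski's decomposition method \cite{Pe}.

Let $U_i$ be the isometry of $L^p$, given by a modulation and a linear change of variables, that moves spectrum from $Q_i$ to $B_1$. Sampling $w_iU_i\mathcal F^{-1}(\psi_i\hat f)$ on a fine lattice gives a bounded local map $M\to Y$. The sampling theorem, with a Schwartz kernel whose spectrum lies in $B_1$, gives a bounded local left inverse.

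Next choose a Schwartz function $g$ with spectrum in $B_{1/10}$ whose translates along a sparse lattice are orthonormal. The map $c\mapsto\sum_iw_i^{-1}U_i^{-1}\sum_kc_{ik}g(\cdot-k)$ from $Y$ to $M$ is bounded and local. Since the sets $A_i(B_{1/10})$ are disjoint, taking coefficients gives a bounded local left inverse.

Thus $Y\cong M\oplus M'$ and $M\cong Y\oplus M''$, where all summands are ranges of local projections on $Y$. These projections act coordinatewise and boundedly on $Y^\infty=\ell^q(I;\ell^p(\mathbb N;\ell^p))\cong Y$. We denote their ranges there by $M^\infty$ and $M'^\infty$. Then
\[
Y\cong M^\infty\oplus M'^\infty\cong M\oplus M^\infty\oplus M'^\infty\cong M\oplus Y\cong M''\oplus Y\oplus Y\cong M .
\]

Let $\Phi:I\to I'$ be a quasi-isometric embedding of the index sets, and join $i$ to all $i'$ within a fixed distance of $\Phi(i)$. This bipartite graph has bounded degree. Split the copy of $\ell^p$ at each nonisolated vertex into one copy for each edge, and identify copies along edges. This embeds $\ell^q(I;\ell^p)$ into $\ell^q(I';\ell^p)$. If $\Phi$ is a quasi-isometry, we can arrange that no vertex is isolated, and the embedding is onto.
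\end{proof}

Theorem \ref{cover} and Proposition \ref{lift} prove the second theorem of the introduction. They also show that $M^{s_1,\alpha}_{p,q}(G)$ embeds geometrically into $M^{s_2,\alpha}_{p,q}(H)$ exactly when $G$ is isomorphic to a stratified subgroup of $H$ generated by horizontal vectors. In particular, $M^{s,\alpha}_{p,q}(\R^k)$ embeds exactly when the first layer of $H$ contains a $k$-dimensional abelian subspace. This number can be smaller than the rank, so it should replace the rank in \cite[Theorem 6.4]{B}.

\section{Looking Back and Ahead}\label{s7}

The questions of the introduction have the following answers.
\begin{enumerate}[label=\arabic*)]
\item In step at most two, every quasi-isometry lifts to the function spaces by Proposition \ref{lift}.
\item By Theorem \ref{cover}, the covering determines $G$. It determines $\alpha\in[0,1)$ except on $\R^n$ and $\mathbb H_n$, where all values of $\alpha$ give the same geometry.
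\item By Theorem \ref{main}, only $\R^n$ and $\mathbb H_n$ have quasiconformal homeomorphisms that are not bi-Lipschitz.
\end{enumerate}

Two problems are not settled here. Theorem \ref{main} concerns maps of the whole group, and the reductions in Section \ref{s3} use this. We do not prove the local regularity conjecture, which asks whether every quasiconformal map between open subsets of a rigid group is smooth. The estimates of Section \ref{s4} are local and may be useful for it. Secondly, for $\alpha_1\ne\alpha_2$ we have reduced the existence of geometric embeddings to the existence of maps satisfying \eqref{stretch}, but we do not have an algebraic criterion for these.

\end{document}
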